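# The normal and average orders of the Erdős–Hooley Delta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a constant $\zeta$ such that $\Delta(n)=(\log\log n)^{\zeta+o(1)}$ for almost all $n$, and $\sum_{n\le x}\Delta(n)=x(\log\log x)^{1+\zeta+o(1)}$. We characterise $\zeta$ by an optimisation problem on binary trees and show that $0.355<\zeta<0.36$. This proves one conjecture of Ford, Green and Koukoulopoulos and disproves another, which predicted the exponent $0.35332\ldots$.

## 1. Introduction

For a typical integer $n$, the numbers $\log\log p$ with $p\mid n$ behave like a Poisson process. De la Bretèche and Tenenbaum [BT1], following Erdős and Sofos, quantified this for the gaps between consecutive prime factors. We study what this structure implies for the clustering of divisors, measured by the Erdős–Hooley function
$$\Delta(n)=\max_{u\in\mathbb R}\#\{d\mid n: e^u<d\le e^{u+1}\}.$$

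The best known bounds for almost all $n$ are
$$(\log\log n)^{\eta-o(1)}\le\Delta(n)\le(\log\log n)^{0.6102\ldots+o(1)},\qquad \eta=0.35332\ldots.$$
They are due to Ford, Green and Koukoulopoulos [FGK] and to de la Bretèche and Tenenbaum [BT2] respectively, after work of Maier and Tenenbaum [MT1, MT2].

For the mean value, first studied by Hooley [Ho], the best known bounds are
$$x(\log\log x)^{1+\eta-o(1)}\le\sum_{n\le x}\Delta(n)\ll x(\log\log x)^{5/2}.$$
The lower bound is due to Ford, Koukoulopoulos and Tao [FKT]. The upper bound is due to de la Bretèche and Tenenbaum [BT3], refining Koukoulopoulos and Tao [KT].

Let $\mathbf A$ contain each positive integer $i$ independently with probability $1/i$. As in [FGK], let $\beta_k$ be the supremum of the $c<1$ such that $\mathbf A\cap[D^c,D]$ has $k$ distinct subsets with equal sums, with probability tending to $1$ as $D\to\infty$. The sequence $\beta_k$ is non-increasing, and using two consecutive ranges gives $\beta_{kl}\ge\beta_k\beta_l$. Hence
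$$\zeta:=\lim_{k\to\infty}\frac{\log k}{\log(1/\beta_k)}\ \text{ exists, and }\ \beta_k\le k^{-1/\zeta}.\tag{1.1}$$

**Theorem.** *We have $0.355<\zeta<0.36$, and the following hold.*

*(a) For every $\varepsilon>0$, the integers with $(\log\log n)^{\zeta-\varepsilon}\le\Delta(n)\le(\log\log n)^{\zeta+\varepsilon}$ have density $1$.*

*(b) $\displaystyle\sum_{n\le x}\Delta(n)=x(\log\log x)^{1+\zeta+o(1)}$ as $x\to\infty$.*

*(c) $\frac1{150}k^{-1/\zeta}\le\beta_k\le k^{-1/\zeta}$ for all $k\ge2$.*

The lower bound in (a), expressed in terms of $\zeta$, is from [FGK]. The upper bound is their Conjecture 2 for integers. Their Conjecture 1, that $\zeta=\eta$, is false. We do not obtain a closed formula for $\zeta$, but (3.3) and (6.3) determine it to any accuracy from finite-dimensional optimisation problems.

Let $\alpha_k$ be the supremum of the $\alpha$ such that almost all $n$ have divisors $d_1<\dots<d_k\le d_1(1+(\log n)^{-\alpha})$. Mao and Song [MS] and Hou and Zhao [HZ] proved that $\alpha_k=\beta_k/(1-\beta_k)$. So (c) gives $\alpha_k\asymp k^{-1/\zeta}$, where the previous upper bound was $(\log2)/(k+1)$ [MT2].

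**Method.** We use the entropy framework of [FGK], including their first-moment argument and their use of submodularity with symmetry. The main new step is a coupling (§4) which replaces an arbitrary configuration of close divisors, with all its linear dependencies, by a tree. Tree configurations can be moved off the smallest primes at a bounded cost (§3), and this makes the upper and lower exponents agree. For (b) we use the martingale underlying [KT, FKT], together with a new bound for the density of a random Bernoulli convolution.

## 2. Notation and quoted results

We write $H$ for Shannon entropy and $h$ for the binary entropy function, with natural logarithms.

Let $X$ be the space of linear forms on $\mathbb Q^k$ that vanish at $\mathbf 1=(1,\dots,1)$. For $u\subseteq[k]$, let $\mathbf 1_u$ be its indicator vector, and let $X_u$ be the span of the forms $x_i-x_j$ with $i,j\in u$. For a subspace $W\subseteq X$ and a vector $\omega$, let $W(\omega)$ be the class of $\omega$ modulo $W^\perp$. It records the values at $\omega$ of the forms in $W$.

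**Theorem A** [FGK, Theorem 3]. *For each $\varepsilon>0$, almost all $n$ satisfy $\Delta(n)\ge(\log\log n)^{\zeta-\varepsilon}$.*

**Theorem B** [FGK, Theorem 7, in dual notation]. *Let $r=k-1$, and let $\mathbb Q\mathbf 1=V_0\subsetneq\dots\subsetneq V_r=\mathbb Q^k$ be spanned by vectors of $\{0,1\}^k$. Put $U_m=V_m^\perp$. Let $\omega^m$ be a random element of $V_m\cap\{0,1\}^k$, and let $\ell_m\ge0$ and $c>0$. Suppose that*
$$\Gamma(\mathbf W):=\sum_{m=1}^r\ell_m\big(H(W_m(\omega^m))-\dim W_m/U_m\big)-c\dim W_r\ge0$$
*for all chains $X\supseteq W_1\supseteq\dots\supseteq W_r$ with $W_m\supseteq U_m$. Then $\beta_k\ge c/(c+\sum\ell_m)$.*

See [MS] for local corrections to the proof. In [FGK], strict inequality is assumed unless $W_m=U_m$ for all $m$. This assumption is removed in [MS, HZ], as follows. Choose a cube vector $x_m\in V_m\setminus V_{m-1}$. Increase $\ell_m$ by $\varepsilon^m$, and mix in with that weight the uniform law on $\{0,x_m,\mathbf 1-x_m\}$. If $m$ is least with $W_m\ne U_m$, then $W_m=U_{m-1}$. By concavity, $\Gamma$ increases by at least $\varepsilon^m(\log3-1)-r\sum_{i>m}\varepsilon^i$, which is positive for small $\varepsilon$.

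We also use the prime number theorem, the fundamental lemma of the sieve, the Kubilius model [Te], and [HT, Theorem 61]:
$$\sum_{n\le x}\Delta(n)\ll\frac x{\log x}\sum_{n\le x}\frac{\Delta(n)}n.\tag{2.1}$$

## 3. Tree systems

Consider a rooted binary tree with leaf set $[k]$, and identify each vertex with its set of leaves. Internal vertices are called *nodes*. A node $u$ has two children $u',u''$. Number the nodes $u_1,\dots,u_r$, where $r=k-1$, with parents before children, and put $A_m=\{u_1,\dots,u_m\}$. A *forest* is a set of nodes closed under passing to descendant nodes.

Let $b=(b_u)$ be a random family of bits indexed by the nodes. A vertex $u$ is *lit* if $b_v=1$ for some node $v\subseteq u$. Let $\pi_u$ be the probability that $u$ is lit. For a forest $F$, put
$$S(b,F)=H(b_u:u\in F)+\log2\sum_{u\text{ maximal in }F}\pi_u.$$
The last sum equals $\sum_{u\in F}(\pi_u-\pi_{u'}-\pi_{u''})$. Thus $S$ is submodular in $F$ and concave in the law of $b$.

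A *tree system* consists of a numbered tree, lengths $\ell_1,\dots,\ell_r\ge0$, and random families $b^m$ vanishing outside $A_m$. It has *margin $c$* if
$$G(\mathbf F):=\sum_{m=1}^r\ell_m\big(S(b^m,F_m)-|F_m\cap A_m|\big)\ge c|F_r|\tag{3.1}$$
for all chains of forests $F_1\supseteq\dots\supseteq F_r$. Define
$$\delta_k=\max\Big\{\ell_r:\ \text{tree systems with }k\text{ leaves, margin }0\text{ and }\sum\ell_m\le1\Big\}.$$

A *weight* is a function $Y\ge0$ on the nodes with $Y_v\ge Y_u$ whenever $v\subseteq u$. Put $w_u=Y_u-Y_{\text{parent of }u}$, with $w_u=Y_u$ at the root. Define
$$S(b,Y)=\int_0^\infty S(b,\{Y\ge y\})\,dy=\int_0^\infty H(b_u:Y_u\ge y)\,dy+\log2\sum_uw_u\pi_u,$$
$$\Phi(A,Y)=\max_{b\text{ vanishing outside }A}S(b,Y)-\sum_{u\in A}Y_u.$$

Call $b$ *fair* if the probability of each of its values depends only on the set of lit nodes. We can make $b$ fair by replacing the bit at every node that has a lit child by an independent fair coin. This preserves the lit set. For each forest $F$ it averages the law of $(b_u)_{u\in F}$ over classes, so it does not decrease $S(b,F)$. We may therefore assume in (3.1) that every $b^m$ is fair.

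**Proposition 3.1.** *If a tree system with $k$ leaves has margin $c>0$ and $c+\sum\ell_m\le1$, then $\beta_k\ge c$.*

*Proof.* For a fair $b$ and an independent fair coin $\epsilon$, define $\omega\in\{0,1\}^k$ by
$$\omega=\epsilon\mathbf 1+\sum_ub_u\mathbf 1_{u''}\pmod 2.$$
The map $(\epsilon,b)\mapsto\omega$ is a bijection, and $\omega$ is constant on $u$ exactly when $u$ is unlit. Let $\iota_u$ complement a vector on $u$ if it is non-constant there, and fix it otherwise. By fairness, $\iota_u$ preserves the law of $\omega$.

Put $X_F=\sum_{u\in F}X_u$, which has dimension $|F|$. The variable $X_F(\omega)$ records $(b_u)_{u\in F}$ together with the value of $\omega$ at one fixed leaf of each lit maximal node of $F$. The maps $\iota_u$ show that these values are conditionally independent fair coins. Hence $H(X_F(\omega))=S(b,F)$.

*Step 1.* We claim that if $W\subseteq X_u$ has codimension $d$ and does not annihilate $\mathbf 1_{u'}$, then
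$$H(X_u(\omega)\mid W(\omega))\le d.\tag{3.2}$$
A fibre of $W$ in $\mathbb Q^u$ is an affine space parametrised by some $d+1$ coordinates, and it is invariant under adding $\mathbf 1_u$. The all-zero and all-one parameters therefore give the same class modulo constants. So a fibre contains at most $2^{d+1}-1$ classes of cube points. This proves (3.2) for $d\ne1$.

Let $d=1$, and write $x^{ij}$ for the point of a fibre with parameters $(i,j)$. Then $x^{01}+x^{10}=2x^{00}+\mathbf 1_u$. If three classes of cube points occur, parity forces them to be $0,x,\mathbf 1_u-x$ for some $x$. Only the fibre through $0$ can have this form, and if it does not, the entropy is at most $\log2$.

Otherwise $x\ne\mathbf 1_{u'},\mathbf 1_{u''}$, so $x$ is non-constant on a child $v$ of $u$. Then $\iota_v$ maps $\{x,\mathbf 1_u-x\}$ to a disjoint pair of non-constant vectors. If $q$ is the probability that $\omega$ is constant on $u$, the pair thus has probability at most $(1-q)/2$. Apply Gibbs' inequality with reference probabilities $(\frac25,\frac3{10},\frac3{10})$ on this fibre and $\frac12$ on the other fibres. The entropy is at most $q\log\frac52+\frac{1-q}2\log\frac{20}3<1$. This proves (3.2).

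*Step 2.* Let $V_m$ consist of the vectors that are constant on each node outside $A_m$. Then $U_m=\sum_{u\notin A_m}X_u$. Construct $\omega^m$ from $b^m$ as above.

The function $\Gamma$ of Theorem B takes finitely many values, and it is submodular under termwise sum and intersection. So it has a minimiser $\mathbf W$ containing all other minimisers. We show, from the root downwards, that for each node $u$ and each $m$,
$$X_u\subseteq W_m\quad\text{or}\quad W_m\perp\mathbf 1_{u'},\mathbf 1_{u''}.\tag{$*$}$$
By $(*)$ for the parent, or trivially at the root, each $m$ satisfies $X_u\subseteq W_m$ or $W_m\perp\mathbf 1_u$.

Let $\sigma$ negate the coefficients of a form on $u$. Replace $W_m$ by $\sigma W_m$ whenever $W_m\perp\mathbf 1_u$. For such $m$ we have $\sigma U_m=U_m$ and $\sigma W_m\subseteq W_m+X_u$, so the result is an admissible chain. It has the same value of $\Gamma$, since $(\sigma w)(\omega)=w(\iota_u\omega)$ when $w\perp\mathbf 1_u$. It therefore equals $\mathbf W$. Consequently, for these $m$, the part supported on $u$ of any form in $W_m$ lies in $W_m\cap X_u$.

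Next replace $W_m$ by $W_m+X_u$ whenever $W_m\cap X_u$ does not annihilate $\mathbf 1_{u'}$. These $m$ form an initial segment, so we again have a chain. By (3.2), $\Gamma$ does not increase, so maximality gives $X_u\subseteq W_m$ for these $m$. Together with the preceding paragraph, this proves $(*)$.

Put $F_m=\{u:X_u\subseteq W_m\}$. Then $W_m$ contains $X_{F_m}$, and it annihilates the independent vectors $\mathbf 1$ and $\mathbf 1_{u''}$ for $u\notin F_m$. Counting dimensions gives $W_m=X_{F_m}$. Hence $\Gamma(\mathbf W)=G(\mathbf F)-c|F_r|\ge0$, and Theorem B applies. ∎

**Lemma 3.2 (pruning).** *For $k\ge3$ there is a tree system with at least $k/2$ leaves, margin $\delta_k/20$, and total length at most $1-\delta_k$.*

*Proof.* Take a fair system attaining $\delta_k$. A *cherry* is a node whose children are both leaves. Turn every cherry into a leaf and discard its bit. For a forest $F$ of the pruned tree, let $F^+$ be $F$ together with the cherries whose parents lie in $F$.

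Let $j\in F^+\cap A_m$ be a cherry, and put $p=\mathbb P(b_j^m=1)$. Discarding $b_j^m$ loses entropy at most $h(p)$. It can affect whether an ancestor is lit only when $b_j^m=1$ and the parent's bit is $0$, which has probability $p/2$. So the loss in $S(b^m,F^+)$ is at most
$$h(p)+\tfrac p2\log2\le\log(1+\sqrt2)<1$$
for each such cherry. Hence each bracket in (3.1) for $F$ in the pruned tree is at least the original bracket for $F^+$.

A component of $F^+$ has $n\ge2$ nodes, of which at most $n-1$ lie in $F$. Its contribution to $S(b^r,F^+)-|F^+|$ is at most
$$\log(2^{n+1}-1)-n\le-(2-\log7)(n-1)\le-(n-1)/20.$$
Decreasing $\ell_r$ from $\delta_k$ to $0$ therefore gives (3.1) for the pruned tree with $c=\delta_k/20$. Finally, merge each step that introduced a cherry with the preceding step, adding the lengths and mixing the laws. Concavity preserves (3.1). ∎

Proposition 3.1, Lemma 3.2 and (1.1) give
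$$\delta_k\le20\beta_{\lceil k/2\rceil}\le20(k/2)^{-1/\zeta}\qquad(k\ge3).\tag{3.3}$$

## 4. Removing linear dependencies

Fix a numbered tree, an integer-valued weight $Y$, and a subspace $U\subseteq X$. We define subspaces $W_u^y$ for integers $y\ge0$. Put $W_u^0=X$. For a leaf $u$, put $W_u^y=U$ when $y\ge1$. For a node $u$, put
$$Z_u^y=\sum_{i+j=y}W_{u'}^i\cap W_{u''}^j,\qquad W_u^y=\begin{cases}X_u+U,&1\le y\le Y_u,\\ Z_u^y,&y>Y_u.\end{cases}$$
By induction, $U\subseteq W_u^y\subseteq X_u+U$ for $y\ge1$, and $Z_u^y=X_{u'}+X_{u''}+U$ for $1\le y\le Y_u$. Also $W_u^y$ decreases with $y$ and increases with $U$ and $Y$. Write $W^y=W^y(U,Y)$ for the space at the root.

**Proposition 4.1.** *Let $A$ be one of the sets $A_m$. Suppose that*
$$X_u\subseteq U\quad(u\notin A),\qquad X_u\not\subseteq X_{u'}+X_{u''}+U\quad(u\in A).\tag{4.1}$$
*Then $\sum_{y\ge1}\dim W^y/U=\sum_{u\in A}Y_u$, and every random $\omega\in\{0,1\}^k\cap U^\perp$ satisfies*
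$$\sum_{y\ge1}\big(H(W^y(\omega))-\dim W^y/U\big)\le\Phi(A,Y).$$

*Proof.* Any two filtrations of a vector space have a common adapted basis. So $X/U$ has a basis with labels $(\lambda_i,\mu_i)$ such that $W_{u'}^y/U$ is spanned by the vectors with $\lambda_i\ge y$, and $W_{u''}^y/U$ by those with $\mu_i\ge y$. Then $Z_u^y/U$ is spanned by those with $\lambda_i+\mu_i\ge y$. The dimension sums of the two children therefore add. By (4.1), passing from $Z_u$ to $W_u$ adds $Y_u$ if $u\in A$, and nothing otherwise. This proves the first assertion.

For the second, let $p_u$ be the probability that $\omega$ is non-constant on $u$. We prove the following by induction on $u$. All sums over $y$ start at $1$.

**Claim.** *Let $R_1,R_2,\dots$ be finite-valued random variables on the same space as $\omega$, each a function of the previous one, and eventually constant. On an extension of that space there are bits $b_v$, for nodes $v\subseteq u$, which vanish outside $A$ and have two properties. First, $\omega$ is constant on $u$ whenever $u$ is unlit. Second, with $B_u^y=(b_v:v\subseteq u,\ Y_v\ge y)$,*
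$$\sum_yH(W_u^y(\omega),R_y)\le\sum_yH(B_u^y,R_y)+\log2\Big(Y_up_u+\sum_{v\subsetneq u}w_v\pi_v\Big).\tag{4.2}$$

If $u$ is a leaf or $u\notin A$, then $W_u^y=U$ and $p_u=0$, and we take all bits to be zero. Suppose now that $u\in A$.

*The bit at $u$.* If $\omega$ is constant on both children, let $b_u$ indicate that it is non-constant on $u$. Otherwise let $b_u$ be a fresh fair coin. For $y\le Y_u$ we have
$$H(X_u(\omega)\mid Z_u^y(\omega),R_y)\le H(b_u\mid Z_u^y(\omega),R_y)+\log2\,(p_u-p_{u'}-p_{u''}).$$
To see this, note that the conditioning determines on which children $\omega$ is constant. If it is constant on both, the missing information is $b_u$ and, when $b_u=1$, one more bit. If it is constant on exactly one, at most one bit is missing. If on neither, nothing is missing.

Put $R_y^*=(R_y,b_u)$ for $y\le Y_u$, and $R_y^*=R_y$ otherwise. Then
$$\sum_yH(W_u^y(\omega),R_y)\le\sum_yH(Z_u^y(\omega),R_y^*)+Y_u\log2\,(p_u-p_{u'}-p_{u''}).\tag{4.3}$$

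*Separating the children.* List the following random variables as $x_1,\dots,x_n$, in decreasing order of $\lambda+\mu$:

- the values at $\omega$ of the adapted basis, with their labels;
- each $R_y^*$, with label $(y,0)$, up to the last non-constant one;
- $\omega$ itself, with label $(0,0)$.

Construct a second list $\tilde x$ recursively. If $\tilde x_{<i}=x_{<i}$ and $\min(\lambda_i,\mu_i)=0$, set $\tilde x_i=x_i$. Otherwise use fresh randomness to sample $\tilde x_i$ from the conditional law of the $i$th variable given the history $\tilde x_{<i}$.

Given both histories, each of $x_i,\tilde x_i$ has the conditional law prescribed by its own history. They are conditionally independent when $\lambda_i,\mu_i>0$. In particular $\tilde x$ has the same law as $x$, and it includes a copy $\tilde\omega$ of $\omega$. By the chain rule, and because conditioning reduces entropy,
$$H(W_{u'}^y(\omega),W_{u''}^y(\tilde\omega),R_y^*)\ge\sum_i(1_{\lambda_i\ge y}+1_{\mu_i\ge y})H(x_i\mid x_{<i}).$$
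Summing over $y$ and using the order of the list gives
$$\sum_yH(W_{u'}^y(\omega),W_{u''}^y(\tilde\omega),R_y^*)\ge\sum_i(\lambda_i+\mu_i)H(x_i\mid x_{<i})=\sum_yH(Z_u^y(\omega),R_y^*).\tag{4.4}$$

Suppose that $\omega$ is constant on $u'$ and $\tilde\omega$ is constant on $u''$. A basis form with $\lambda_i,\mu_i>0$ lies in $(X_{u'}+U)\cap(X_{u''}+U)$, so $x_i=\tilde x_i=0$. The two lists can first differ only at such an index. Hence $\tilde\omega=\omega$ on this event.

*Induction.* Apply the Claim to $u'$ and $\omega$, with side variables $(W_{u''}^y(\tilde\omega),R_y^*)$. Then apply it to $u''$ and $\tilde\omega$, with side variables $(B_{u'}^y,R_y^*)$.

If $u$ is unlit, then $\omega$ is constant on $u'$ and $\tilde\omega$ is constant on $u''$. So $\omega=\tilde\omega$ is constant on both children, and $b_u=0$ shows that it is constant on $u$.

Combine the two applications with (4.3) and (4.4). The terms involving $p_v$, for a child node $v$ of $u$, total $(Y_v-Y_u)p_v\log2\le w_v\pi_v\log2$. This gives (4.2).

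At the root, with constant $R_y$, the right side of (4.2) is at most $S(b,Y)$. The proposition follows. ∎

## 5. A recursion in the Poisson model

Let $\mathcal P$ be a Poisson process of rate $1$ on $\mathbb R$. The *sum* of a finite set $B\subseteq\mathcal P$ means $\sum_{t\in B}e^t$. Let $D_T$ be the largest number of subsets of $\mathcal P\cap(0,T]$ whose sums lie in an interval of length $1$.

For $T\ge1$, divide $(0,T]$ into $\lceil T\rceil$ equal cells and condition on the number of points in each. We may list the points as independent variables $t_1,\dots,t_N$, where $t_i$ is uniform on a cell with right endpoint $s_i$, and $s_1\le\dots\le s_N$.

A $k$-tuple of subsets is then a sequence $\omega_1,\dots,\omega_N\in\{0,1\}^k$. Let $V_i$ be the span of $\omega_i,\dots,\omega_N$ in $\mathbb R^k/\mathbb R\mathbf 1$. Call $i$ a *pivot* if $V_i\ne V_{i+1}$. The pivot vectors are independent, and $e^{t_i}$ has density $O(e^{-s_i})$. So, for each fixed sequence and each unit ball $B$ in the quotient,
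$$\mathbb P\Big(\sum_ie^{t_i}\omega_i\in B\Big)\ll_k\prod_{i\text{ pivot}}e^{-s_i}.\tag{5.1}$$

**Proposition 5.1.** *Fix $k$ and $\delta\in(\delta_k,1)$. There is $c>0$ such that $\mathbb P(D_T>kD_{\delta T})\ll e^{-cT}$.*

*Proof. Step 1: weights.* Fix $\delta'\in(\delta_k,\delta)$. Consider numbered trees with $k$ leaves, and lengths with $\sum\ell_m\le1$ and $\ell_r\ge\delta'$. By the definition of $\delta_k$ and compactness, $\max_{(b^m)}\min_{\mathbf F}G(\mathbf F)\le-2\varepsilon$ for a uniform $\varepsilon>0$.

Since $G$ is concave in the laws, the minimax theorem gives a distribution on chains whose average of $G$ is at most $-2\varepsilon$ for all laws. Round its probabilities to multiples of $1/L$, with $L$ depending only on $k$ and $\varepsilon$. We obtain $L$ chains whose values of $G$ always total at most $-\varepsilon L$.

Let $Y_u^m$ count those chains with $u\in F_m$. Then $L\ge Y^1\ge\dots\ge Y^r$ are integer weights. Repeatedly replacing two forests by their union and intersection shows that $S(b,Y^m)$ is at most the sum of the $L$ values $S(b,F_m)$. Therefore
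$$\sum_m\ell_m\Phi(A_m,Y^m)\le-\varepsilon L.\tag{5.2}$$

*Step 2: a violated entropy condition.* Fix a small $\kappa>0$. Outside an event of exponentially small probability, $|N-T|\le\kappa T$ and $|s_i-i|\le\kappa T$ for all $i$. Condition on such cell counts.

If $D_T>kD_{\delta T}$, there are $k$ subsets with sums in a unit interval and with distinct intersections with $(\delta T,T]$. Let $(\omega_i)$ describe them. Starting from $[k]$, split each non-singleton $u$ according to the values of $\omega_{i(u)}$, where $i(u)$ is the largest $i$ such that $\omega_i$ is non-constant on $u$. This gives a binary tree. Each $i(u)$ is a pivot, and $i(u)\ge\delta'N$ if $\kappa$ is small.

Number the nodes by decreasing $i(u)$. Put $\ell_m=(i(u_m)-i(u_{m+1}))/N$, with $i(u_{r+1})=0$, and take the weights from Step 1. Let $U_i=V_i^\perp\subseteq X$.

For $i(u_{m+1})<i\le i(u_m)$, the pair $(U_i,A_m)$ satisfies (4.1). Indeed, if $u\notin A_m$, then every $\omega_j$ with $j\ge i$ is constant on $u$. If $u\in A_m$, then $\omega_{i(u)}$ annihilates $X_{u'}+X_{u''}+U_i$ but not $X_u$. Put $W_i^y=W^y(U_i,Y^m)$ for these $i$, and $W_i^y=U_i=X$ for $i>i(u_1)$. These spaces increase with $i$.

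The pivots cut $[1,N]$ into at most $k$ intervals on which all these spaces are constant. Let $\bar\omega_i$ have the empirical law of the $\omega_j$ on the interval containing $i$. Apply Proposition 4.1 to each $\bar\omega_i$, sum over $i$, and use (5.2). Only $y\le kL$ contribute. So for some $y$ the spaces $W_i=W_i^y$ satisfy
$$\sum_{i\le N}\big(H(W_i(\bar\omega_i))-\dim W_i/U_i\big)\le-\varepsilon N/k.\tag{5.3}$$

*Step 3: the first moment.* There are $T^{O(1)}$ choices for the tree, pivots, pivot vectors, weights, $y$ and empirical laws. Fix a choice satisfying (5.3). By the entropy bound for multinomial coefficients, there are at most $\exp\sum_iH(W_i(\bar\omega_i))$ sequences of classes $(W_i(\omega_i))_i$. For each one that occurs, fix a representative $(\omega_i^*)$ with these data.

Suppose that a tuple with these classes has its sums in a unit interval. Then, in $\mathbb R^k/\mathbb R\mathbf 1$, the vector $\sum e^{t_i}\omega_i^*$ lies within $O(1)$ of
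$$\Big\{\sum_iv_i:\ v_i\in W_i^\perp,\ |v_i|\ll e^{s_i}\Big\}.$$
Use an orthonormal basis adapted to the decreasing spaces $W_i^\perp$. It shows that this neighbourhood is covered by $\exp(\sum_i\dim W_i^\perp+O_k(\kappa T))$ unit balls.

The pivots sum to $\sum_i\dim V_i$. So (5.1) bounds the probability of this event by $\exp(-\sum_i\dim W_i/U_i+O_k(\kappa T))$. By (5.3), the total probability is at most $T^{O(1)}\exp(-\varepsilon N/k+O_k(\kappa T))$. Taking $\kappa$ small completes the proof. ∎

## 6. The normal order

Let $\lambda_p=1/p$ for all primes $p$, or $\lambda_p=1/(p+1)$ for all $p$. By the prime number theorem, we can tile a half-line $(t_0,\infty)$, with $t_0<0$, by consecutive intervals $I_p$ of length $-\log(1-\lambda_p)$ such that $|e^t-\log p|\ll e^{-t}$ on $I_p$.

Let $\mathbf n_y$ be the product of the $p\le y$ for which $I_p$ meets $\mathcal P$. Each $p$ occurs independently with probability $\lambda_p$. Let $T=\log\log y+o(1)$ be the right endpoint of the last interval used.

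Put $\Xi=1+\sum_{t\in\mathcal P,\,t>0}e^{-t}$ and $n_0=|\mathcal P\cap(t_0,0]|$. Let $n_1$ count the points that share their interval $I_p$ with another point. All three are almost surely finite. Removing one prime or one point changes a concentration by a factor of at most $2$, and replacing $\log p$ by $e^t$ moves each sum by $O(\Xi)$. Hence
$$\Delta(\mathbf n_y)\ll2^{n_0}\Xi\,D_T,\qquad D_T\ll2^{n_1}\Xi\,\Delta(\mathbf n_y).\tag{6.1}$$

Take $\lambda_p=1/p$ and $y=x^{1/v}$, where $v=\log\log\log\log x$. Let $n$ be uniform on $[1,x]$. By the Kubilius model, the product of the primes $p\le y$ dividing $n$ is within $o(1)$ of $\mathbf n_y$ in total variation. The cofactor has at most $v+\Omega(n)-\omega(n)$ prime factors, and $\Omega(n)-\omega(n)$ has bounded mean. Also $\Delta(a)\le\Delta(ab)\le d(b)\Delta(a)$, where $d$ is the divisor function.

We can therefore couple $n$ and $\mathcal P$ so that $\log\Delta(n)=\log D_T+o(\log T)$ in probability. Theorem A and the monotonicity of $D_T$ give
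$$\mathbb P(D_T\ge T^{\zeta-\varepsilon})\to1\qquad(T\to\infty).\tag{6.2}$$

Now apply Proposition 5.1 at $T,\delta T,\delta^2T,\dots$, stopping at a scale $T_0\asymp\log\log T$. The failure probabilities total $o(1)$, and $D_{T_0}\le2^{|\mathcal P\cap(0,T_0]|}=T^{o(1)}$ in probability. So, with probability $1-o(1)$,
$$D_T\le T^{\log k/\log(1/\delta)+o(1)}.$$
By (3.3), the exponent can be made smaller than $\zeta+\varepsilon$. This proves part (a).

Comparing the last bound with (6.2), and letting $\delta$ decrease to $\delta_k$, we also obtain
$$\delta_k\ge k^{-1/\zeta}.\tag{6.3}$$

## 7. The size of $\zeta$

### 7.1. The lower bound

The construction in [FGK] splits all nodes of a given depth at the same scale. We gain by splitting siblings at different scales.

In the infinite binary tree, give the root time $1$. Give the children of a vertex of time $\tau$ the times $\tau/6$ and $3\tau/25$. Define $\zeta_0$ by $6^{-\zeta_0}+(3/25)^{\zeta_0}=1$. At exponent $0.355$ this sum is $1.00046\ldots$, so $\zeta_0>0.355$.

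Take as nodes the vertices with $\tau\ge\delta$. The values $\tau^{\zeta_0}$ at the leaves sum to $1$, so there are $k\ge\delta^{-\zeta_0}$ leaves. Number the nodes by decreasing time, and put $\ell_m=\tau(u_m)-\tau(u_{m+1})$, with $\tau(u_{r+1})=0$.

Let $p=3/8$. At time $t$, generate the bits at the nodes with $\tau(u)>t$ from the bottom upwards. If both children are unlit, let $b_u=0$ with probability $p$. Otherwise use a fair coin. This defines $b^m$ for $\tau(u_{m+1})\le t<\tau(u_m)$.

Then $S(b,F)=\sum_{u\in F,\,\tau(u)>t}f_u(t)$, where
$$f_u(t)=(q'+q'')\log2-\gamma q'q'',\qquad\gamma=(1+p)\log2-h(p)=0.291514\ldots,$$
and $q',q''$ are the probabilities that the children of $u$ are unlit. Each of these is $p$ raised to the number of nodes of time greater than $t$ in that child's subtree.

As $\gamma<\log2$, the function $f_u$ increases with $q'$ and $q''$, and hence with $t$. Each $G(\mathbf F)$ is a sum of integrals of $f_u-1$ over final segments of $[0,\tau(u)]$. So the system has margin $0$ if every $f_u$ has mean at least $1$ on $[0,\tau(u)]$.

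Counting all vertices of the infinite tree only decreases $q'$ and $q''$. By self-similarity, it is then enough to treat the root of the infinite tree. Put $Q=\int_0^1q'q''\,dt$. The five largest non-root times are $\frac16,\frac3{25},\frac1{36},\frac1{50},\frac1{50}$, so
$$Q\le1-(1-p)\Big(\frac16+\frac{3p}{25}+\frac{p^2}{36}+\frac{p^3+p^4}{50}\Big)<0.864375.$$
A child of time $\lambda$ has $\int_0^1q\,dt=1-\lambda+\lambda pQ$. With $s=\frac16+\frac3{25}$, this gives
$$\int_0^1f\,dt=(2-s)\log2-(\gamma-sp\log2)Q>1.18759-0.217001\cdot0.864375>1.$$
Thus $\delta_k\ge\delta\ge k^{-1/\zeta_0}$ for arbitrarily large $k$. By (3.3), $\zeta\ge\zeta_0>0.355$.

Part (c) follows, since (3.3) and (6.3) give $\beta_k\ge(2k)^{-1/\zeta}/20\ge k^{-1/\zeta}/150$.

### 7.2. The upper bound

Take any numbered tree, and number its leaves after its nodes. Call the earlier of two siblings the *elder*. Give the root weight $1$. Give the elder child of $u$ weight $3Y_u$, and the younger child weight $Y_u/0.252$.

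**Lemma 7.1.** *For every $m$, we have $\Phi(A_m,Y)\le\frac13\log2$.*

*Proof.* List the nodes by decreasing weight. The entropy term in $S(b,Y)$ is then $\sum_uY_uH(b_u\mid\text{earlier bits})$. Let $\Psi_m$ be the maximum of $S(b,Y)$ over $b$ vanishing outside $A_m$, after changing $w_{\rm root}$ from $1$ to $\frac23$. This change costs at most $\frac13\log2$. We have $\Psi_1=\log(1+2^{2/3})<1$. So it suffices to show that $\Psi_m\le\Psi_{m-1}+Y_j$ for $j=u_m$ and $m\ge2$.

Fix the bits listed before $j$. Let $\psi_x$ be the maximum, given $b_j=x$, of the later entropy terms plus the reward $\log2\sum w_u\pi_u$. Optimising the law of $b_j$ gives $Y_j\log(e^{\psi_0/Y_j}+e^{\psi_1/Y_j})$, while forcing $b_j=0$ gives $\psi_0$. It is therefore enough to prove that
$$\psi_1-\psi_0\le zY_j,\qquad z=\log(e-1)=0.541324\ldots.$$

If $b_j=1$, the whole path from $j$ to the root is lit. Since conditioning reduces entropy, there is an optimal law in which the bits at the strict ancestors of $j$ are fair coins, and these coins and the subtrees hanging off the path are independent.

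Suppose that the root $v$ of such a subtree is an elder child. Then $v\in A_m$, it is listed after $j$, and it is last in its subtree. Since $w_v=\frac23Y_v$, optimality makes $b_v=0$ with probability $q_0=1/(1+2^{2/3})$ when its children are unlit. Hence $\mathbb P(v\text{ unlit})\le q_0$.

For $b_j=0$, keep these laws on the side subtrees. Going up the path, let $b_u=0$ with probability $1/e$ if both children are unlit, and use a fair coin otherwise. We compare this law with the optimum for $b_j=1$.

For $u$ on the path, let $L_u$ be the expected loss, given that $u$ is unlit, from the reward at $u$ and from all terms at its strict ancestors. Then $\psi_1-\psi_0\le L_j$, and $L_{\rm root}=\frac23\log2<z$. If $u$ has parent $\hat u$ and sibling $v$, then
$$L_u=w_u\log2+\mathbb P(v\text{ unlit})\big(Y_{\hat u}(\log2-h(1/e))+L_{\hat u}/e\big).$$
If $L_{\hat u}\le zY_{\hat u}$, the last bracket is at most $gY_{\hat u}$, where $g=\log2-1+z=0.234472\ldots$. According as $u$ is the elder or the younger child, $L_u/Y_u$ is then at most
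$$\tfrac23\log2+\tfrac13g=0.54025\ldots\qquad\text{or}\qquad0.748\log2+0.252\,q_0g=0.541310\ldots.$$
Both numbers are less than $z$. Induction down the path gives $L_j\le zY_j$. ∎

Suppose that a system on this tree has margin $c$ and total length at most $1$. Apply (3.1) to the constant chains $\{Y\ge y\}$ and integrate over $y$. Lemma 7.1 gives $c\sum_{\rm nodes}Y_u\le\frac13\log2$.

Define $a$ by $3^{-a}+0.252^a=1$. At exponent $9/16$ this sum is $0.99959\ldots$, so $a<9/16$. We have $\sum_{\rm leaves}Y^{-a}=1$. If there are $k$ leaves, convexity gives
$$k^{1+1/a}\le\sum_{\rm leaves}Y\le7\sum_{\rm nodes}Y.$$
Hence $c\le2k^{-1-1/a}$. Lemma 3.2 now gives $\delta_k\ll k^{-1-1/a}$, and (6.3) gives $\zeta\le a/(1+a)<0.36$.

## 8. The mean value

Put
$$N_t=|\mathcal P\cap(0,t]|,\quad M_t=2^{N_t}e^{-t},\quad M_t^*=\max_{0\le s\le t}M_s,\quad\Sigma_t=2+\sum_{s\in\mathcal P\cap(0,t]}e^{s-t}.$$
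Write $\tilde{\mathbb P}$ and $\tilde{\mathbb E}$ for the Poisson law of rate $2$. Its density on $(0,t]$ with respect to $\mathbb P$ is the martingale $M_t$.

Let $D_{t,T}$ be the largest number of subsets of $\mathcal P\cap(t,T]$ with sums in an interval of length $e^t$. It is $D_{T-t}$ for the shifted process. Splitting subsets at $t$ and using the pigeonhole principle gives
$$M_tD_{t,T}/\Sigma_t\le D_T\le\Sigma_tD_tD_{t,T}.\tag{8.1}$$
We will split at the maximum of $M$. Lemmas 8.2 and 8.3 treat the two sides.

**Lemma 8.1.** *Under either law, $\|D_T/M_T^*\|_q\le e^{o(T)}$ for every fixed $q$.*

*Proof.* Condition on the cell counts as in §5. Let $M'$ be the maximum of $M_s$ over the cell endpoints, including $0$, so that $1\le M'\le M_T^*$.

The number of $k$-tuples with sums in a unit interval is at least $D_T^k$. There are $O_k((N+1)^k)$ choices of pivots and pivot vectors. Given these, $\omega_i$ has at most $2^{1+\dim V_i}$ possible values, so there are at most $2^N\prod_{\rm pivots}2^i$ tuples. Since $2^ie^{-s_i}\le M'$, (5.1) gives
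$$\mathbb E(D_T/M')^k\ll_k\mathbb E\big[(N+1)^k2^N\big]\ll_k\mathbb E\,3^N\le e^{4T},$$
and the same holds for $\tilde{\mathbb E}$. Take $k$th roots, with $k$ arbitrarily large. ∎

**Lemma 8.2.** *We have $\mathcal B(T):=\mathbb E[D_T;\,M_T^*\le1]\ll_\varepsilon(1+T)^{\zeta+\varepsilon}$.*

*Proof.* Proposition 5.1, Lemma 8.1 and Cauchy–Schwarz give $\mathcal B(T)\le k\mathcal B(\delta T)+O(1)$ for fixed $\delta\in(\delta_k,1)$. Iterate this, choosing $k$ and $\delta$ by (3.3). ∎

**Lemma 8.3.** *Uniformly in $t$, we have $\tilde{\mathbb E}[(D_t/M_t)^2;\,M_t^*\le2M_t]\ll1$.*

*Proof.* Reflect the process by $s\mapsto t-s$, obtaining a process $\mathcal Q$ of rate $2$. For an interval $J$, let $\nu_J$ be the law of $\sum_{s\in\mathcal Q\cap J}\epsilon_se^{-s}$, where the $\epsilon_s\in\{0,1\}$ are independent fair coins. Put
$$\rho_j=e^j\sup_x\nu_{[0,j)}([x,x+e^{-j}]),\qquad C_j=\{e^s2^{-|\mathcal Q\cap[0,s)|}\le2\text{ for all }0\le s\le j\}.$$
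Then $\rho_t=D_t/M_t$ and $C_t=\{M_t^*\le2M_t\}$. The events $C_j$ decrease with $j$, and Lemma 8.1 gives $\|\rho_j1_{C_j}\|_4\le e^{o(j)}$.

Fix a smooth, compactly supported probability density $\phi$ that is positive on $[-1,1]$. Put $\phi_j(x)=e^j\phi(e^jx)$ and $\chi_j=\phi_j-\phi_{j-1}$. We will show that, for some $c>0$,
$$\tilde{\mathbb P}\big(\|\nu_{[0,j)}*\chi_j\|_\infty>e^{-cj}\big)\ll e^{-cj}.\tag{8.2}$$
This suffices, because convolution with a probability measure does not increase the supremum norm, and so
$$\rho_t\ll\|\nu_{[0,t)}*\phi_{\lfloor t\rfloor}\|_\infty\le\|\phi\|_\infty+\sum_{1\le j\le t}\|\nu_{[0,j)}*\chi_j\|_\infty.$$
The $j$th term is always $O(\rho_j)$. By (8.2) and Hölder's inequality, its $L^2$ norm on $C_t$ is $\ll e^{-cj}+e^{-cj/4+o(j)}$, which is summable.

To prove (8.2), let $j$ be large. Put $\kappa=1/100$, $J=[\kappa j,j)$ and $g=\nu_J*\chi_j$. Let $n=|\mathcal Q\cap J|$ and $m=|\mathcal Q\cap[0,\kappa j)|$. The following hold outside an event of exponentially small probability.

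(i) *We have $1.9j\le n\le3j$ and $1.9\kappa j\le m\le3\kappa j$.* This follows from Poisson tail bounds.

(ii) *We have $\|g\|_\infty\le e^{1.1\kappa j}$.* Indeed, $\|g\|_\infty\ll e^j\sup_x\nu_J([x,x+e^{-j}])$, which is distributed as $e^{\kappa j}D_T/M_T$ with $T=(1-\kappa)j$. Bound $D_T/M_T^*$ by Lemma 8.1 and Markov's inequality. The ratio $M_T^*/M_T$ is distributed as the supremum on $[0,T]$ of the mean-one $\tilde{\mathbb P}$-martingale $e^s2^{-N_s}$. It therefore exceeds $\lambda$ with probability at most $1/\lambda$.

(iii) *We have $\|g\|_2^2\le e^{-j/5}$.* Indeed,
$$\tilde{\mathbb E}\big[2^n|\hat\nu_J(\xi)|^2\big]=\exp\Big(2\int_J\cos(\xi e^{-s})\,ds\Big)\ll1+e^{2j}/\xi^2.$$
Also $\hat\chi_j(\xi)=\hat\chi_0(e^{-j}\xi)$ and $\hat\chi_0(0)=0$. Plancherel's theorem gives $\tilde{\mathbb E}[2^n\|g\|_2^2]\ll e^j$. Now use Markov's inequality, (i), and $1.9\log2>1.3$.

By (iii), the set $B=\{|g|>e^{-j/20}\}$ has measure at most $e^{-j/10}$. Condition on $\mathcal Q\cap J$ and on $m$. The remaining numbers $e^{-s}$ form a vector $a$ with $m$ independent coordinates, each of density at most $e^{\kappa j}$.

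Fix $x$ and $100$ linearly independent vectors $v\in\{0,1\}^m$. Their matrix has a nonzero integer minor of order $100$. So the probability that $x-v\cdot a\in B$ for all of them is at most $(e^{\kappa j}|B|)^{100}$. Summing over the at most $2^{100m}$ choices of vectors gives at most $e^{-6j}$.

Outside this event, at most $2^{100}$ vectors $v\in\{0,1\}^m$ satisfy $x-v\cdot a\in B$. In that case
$$|\nu_{[0,j)}*\chi_j(x)|\le2^{-m}\sum_v|g(x-v\cdot a)|\le e^{-j/20}+2^{100-m}e^{1.1\kappa j}\ll e^{-\kappa j/5}.$$
The function $\nu_{[0,j)}*\chi_j$ is supported in an interval of length $O(j)$ and has derivative $O(e^{2j})$. A union bound over a grid of spacing $e^{-3j}$ proves (8.2). ∎

**The upper bound in (b).** The maximum of $M$ on $[0,T]$ is attained at $0$ or at a point of $\mathcal P$. Apply (8.1) at that point, and use the Mecke formula
$$\mathbb E\sum_{t\in\mathcal P}f(t,\mathcal P)=\int\mathbb Ef(t,\mathcal P\cup\{t\})\,dt.$$
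Adding the point $t$ doubles $M_t$, at most doubles $D_t$, and adds $1$ to $\Sigma_t$. The parts of the process before and after $t$ are independent. Hence
$$\mathbb ED_T\ll\mathcal B(T)+\int_0^T\mathbb E[\Sigma_tD_t;\,M_t^*\le2M_t]\,\mathcal B(T-t)\,dt.$$
The expectation in the integrand equals $\tilde{\mathbb E}[\Sigma_tD_t/M_t;\,M_t^*\le2M_t]$. It is bounded, by Lemma 8.3, Cauchy–Schwarz and $\tilde{\mathbb E}\Sigma_t^2\ll1$. Lemma 8.2 now gives $\mathbb ED_T\ll T^{1+\zeta+\varepsilon}$ for $T\ge1$.

Take $\lambda_p=1/(p+1)$ in §6. Then $\mathbb P(\mathbf n_y=a)\asymp1/(a\log y)$ for squarefree $a$ with all prime factors at most $y$. In (2.1), write $n=ab$ with $a$ squarefree and $b$ squarefull. Since $\sum_{b\text{ squarefull}}d(b)/b$ converges,
$$\sum_{n\le x}\Delta(n)\ll x\,\mathbb E\Delta(\mathbf n_x).$$
In (6.1), $n_0$ is independent of $\Xi D_T$, and the Mecke formula gives $\mathbb E[\Xi D_T]\le3\,\mathbb ED_T$. This proves the upper bound.

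**The lower bound in (b).** We follow the idea of [FKT]. Keep $\lambda_p=1/(p+1)$ and take $y=\exp\sqrt{\log x}$, so that $T\sim\frac12\log\log x$.

For $2\le\Lambda\le e^{T/10}$, let $\theta$ be the first time at which $M_t\ge\Lambda$, or $T/2$ if that is earlier. Then $M_\theta\le2\Lambda$. Under the probability measure $\mathbb P^*=M_\theta\mathbb P$, the process has rate $2$ on $(0,\theta]$ and rate $1$ elsewhere. It can thus be realised inside a process of rate $2$.

Uniformly in $\Lambda$, the following hold with $\mathbb P^*$-probability $1-o(1)$:

- $M_\theta\ge\Lambda$, since $\frac12(2\log2-1)>\frac1{10}$;
- $\sup_{t\le T}\Sigma_t\ll\log T$ and $2^{n_1}\Xi\le\log T$, by comparison with the process of rate $2$;
- $D_{\theta,T}\ge T^{\zeta-\varepsilon}$, by (6.2) and the strong Markov property.

On this event, (8.1) and (6.1) give $\Delta(\mathbf n_y)\ge\Lambda T^{\zeta-2\varepsilon}$. Also $\log\mathbf n_y\ll e^T\log T$, so $\mathbf n_y\le\sqrt x$. For large $x$ the event has $\mathbb P$-probability at least $1/(4\Lambda)$. Integrating over $\Lambda$ gives
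$$\mathbb E[\Delta(\mathbf n_y);\,\mathbf n_y\le\sqrt x]\gg T^{1+\zeta-2\varepsilon}.$$

For each possible value $a\le\sqrt x$ of $\mathbf n_y$, the sieve gives $\gg x/(a\log y)\asymp x\,\mathbb P(\mathbf n_y=a)$ integers $b\le x/a$ with no prime factor at most $y$. The products $ab$ are all distinct, and $\Delta(ab)\ge\Delta(a)$. Hence
$$\sum_{n\le x}\Delta(n)\gg x(\log\log x)^{1+\zeta-2\varepsilon}.$$
This completes the proof of the Theorem. ∎
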